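\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\wt}{\widetilde}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\eb}{\overline{\operatorname{e}}_1}
\DeclareMathOperator{\eh}{e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Resolution of singularities in large characteristic]
{Multiplicities and resolution of singularities in large characteristic}
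\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every projective variety of dimension $d$ over an algebraically closed field of characteristic
$p > 2d^2(d+1)^{d-1}(d+1)!$ admits a birational morphism from a smooth projective variety, and that the preimage of a given proper closed subset can be made a simple normal crossing divisor. The bound depends only on the dimension. The main step, valid in every characteristic, constructs a model on which the multiplicity, the first normal Hilbert coefficient, and the multiplicity of a prescribed boundary are all bounded in terms of $d$.
\end{abstract}

\maketitle

\section*{Introduction}

Hironaka's resolution of singularities in characteristic zero (\cite{Hironaka}) is guided by the multiplicity and its refinements: one blows up inside the locus where an invariant is maximal and shows that the invariant eventually drops. In characteristic $p > 0$ this induction breaks down once multiplicities divisible by $p$ appear. They do appear, however large $p$ is, because a variety may be arbitrarily singular.

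It is natural to look for an invariant better adapted to the Frobenius map. With resolution in mind, Smirnov (\cite{Smirnov}) developed the equimultiplicity theory of Hilbert--Kunz multiplicity. He found that its level sets need not be locally closed, and he asked how it behaves under blowing up and whether a coarser invariant would serve better. Ma, Polstra, Schwede, and Tucker (\cite{MPST}) later showed that it can increase under a birational morphism.

This paper addresses the problem behind those questions, the existence of resolutions. We do not use Hilbert--Kunz multiplicity. Our invariant is built from the first two coefficients of the normal Hilbert polynomial, and we neither stratify by it nor compare its values before and after a blow-up. Instead, projecting from a point decreases a global degree by at least the value of the invariant at that point. This produces a model on which the invariant is bounded in terms of the dimension. If $p$ is large compared with this bound, all the ramification that remains is tame.

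\subsection{Overview of the results}
Let us recall what is known in positive characteristic. Abhyankar (\cite{Abhyankar}) resolved threefolds over algebraically closed fields for $p > 5$, and Cossart and Piltant (\cite{CP}) settled dimension three in general. In arbitrary dimension, de Jong (\cite{deJong}) constructed smooth models after a finite extension of the function field, and Gabber and Temkin controlled the degree of the extension (\cite{ILO, TemkinTame}). Local uniformization is also known after a finite extension (\cite{KK}), which can be taken purely inseparable (\cite{TemkinLU}). Characteristic zero methods resolve a variety when $p$ is large compared with the complexity of its equations (see \cite{AdJ}). To our knowledge, for $d \geq 4$ there was no prime $p$ for which all $d$-dimensional function fields were known to have a smooth projective model, or even to admit local uniformization.

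Our main result gives this for all but finitely many $p$. Put
\[
M_d = 2(d+1)! \qquad \text{and} \qquad N_d = d^2(d+1)^{d-1}M_d.
\]

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p > N_d$. Let $X$ be a projective variety of dimension $d$ over $k$ and let $Z \subsetneq X$ be a closed subset. Then there exist a smooth projective variety $X'$ and a birational morphism $\phi \colon X' \to X$ such that $\phi^{-1}(Z)$ is the support of a simple normal crossing divisor.
\end{theorem}

For example, the theorem applies to all fourfolds when $p > 480000$. We have not tried to optimize the bound. As in \cite{AdJ, BP}, this is resolution in the weak sense: we do not claim that $\phi$ is an isomorphism over the smooth locus of $X \setminus Z$. The theorem implies local uniformization of all valuations (Corollary~\ref{LU}).

The starting point is the method of Albanese (\cite{Albanese}; see \cite{Abhyankar, Lipman, Kollar} for its form in higher dimension). By projecting repeatedly from points of high multiplicity, it shows that every variety is birational to a projective variety whose multiplicities are at most $d!$. This is the source of Abhyankar's condition $p > 5$. That bound alone does not support an induction, because the branch locus of a projection can still be arbitrarily singular. Abhyankar dealt with the branch locus by embedded resolution of surfaces, which has no known analogue in higher dimension. We show that the branch locus and a boundary can be bounded together with the multiplicity.

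\begin{theorem}\label{intro bounded}
Let $F$ be a function field of transcendence degree $d \geq 2$ over an algebraically closed field of any characteristic, and let $f_1, \ldots, f_r \in F^\times$. Then there are a normal projective variety $Y$ with function field $F$ and a reduced divisor $B$ on $Y$ such that the $f_i$ are invertible off $B$, and for every closed point $y \in Y$ there is an $\mf m_y$-primary ideal $I$ with
\[
\eh(I) + 2\eb(I) + \eh(I; B) \leq M_d.
\]
\end{theorem}

Here $\eb(I) \geq 0$ is the first normal Hilbert coefficient, and $\eh(I;B)$ is the multiplicity of $I$ on $B$. The coefficient $\eb$ controls the multiplicity of the ramification divisor of a general projection.

To deduce Theorem~\ref{main} we use Jung's method in the form developed in characteristic zero by Bogomolov and Pantev (\cite{BP}) and by Abramovich and de Jong (\cite{AdJ}): project to $\PP^d$, fiber by lines, and resolve a discriminant in the base by induction. The new ingredients are Theorem~\ref{intro bounded} and the uniform estimate for general projections in Theorem~\ref{projection}. Together they make all the covers in that argument tame.

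\subsection{The structure of the paper}
Section~\ref{prelim} collects the results that we quote. In Section~\ref{albanese} we define the invariant and prove Theorem~\ref{intro bounded}. In Section~\ref{general} we bound the local degrees of a general projection and of its ramification divisor. Section~\ref{resolution} contains the proof of Theorem~\ref{main}. We finish with two applications and some open problems.

\section{Preliminaries}\label{prelim}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\setcounter{theorem}{0}

We work over an algebraically closed field $k$ of characteristic $p > 0$. Section~\ref{albanese} applies without change in characteristic zero. Varieties are integral, and points are closed unless we say otherwise. A {\it model} of a function field $F/k$ is a normal projective variety with function field $F$.

\subsection{Multiplicities and local degrees}
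Let $C = \sum n_j C_j$ be an effective cycle of pure dimension $r \geq 1$ on a variety. If $I$ is an ideal at a point $y$ that has finite colength on each $C_j$, we put $\eh(I; C) = \sum n_j \eh(I\OO_{C_j, y})$.

We will use the geometric formula for multiplicity (\cite[Section~4.3]{Fulton}). Let $I$ be an ideal sheaf of finite colength on an $r$-dimensional projective variety $C$, and let $C' \to C$ be a proper birational morphism with $I\OO_{C'} = \OO_{C'}(-E)$ invertible. Then
\begin{equation}\label{geometric}
\sum_y \eh(I\OO_{C,y}) = -(-E)^r.
\end{equation}

If $(R, \mf m)$ is analytically unramified of dimension $d$ and $I$ is $\mf m$-primary, the integer $\eb(I)$ is defined by
\[
\ell(R/\overline{I^n}) = \eh(I)\binom{n+d-1}{d} - \eb(I)\binom{n+d-2}{d-1} + O(n^{d-2}).
\]
The following theorem of Goto, Hong, and Mandal (\cite{GHM}) applies, in particular, to the local rings of a normal variety.

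\begin{theorem}\label{positivity}
If $R$ is an analytically unramified, formally unmixed local ring of positive dimension, then $\eb(I) \geq 0$ for every $\mf m$-primary ideal $I$.
\end{theorem}

Now let $g \colon Y \to S$ be a morphism to a smooth variety and let $C$ be an effective cycle on $Y$ of pure dimension $\dim S$. The {\it local degree} of $C$ over $S$ at $y$ is
\[
\deg_y(C/S) = \eh(\mf m_{g(y)}\OO_{Y,y}; C).
\]
We set it to be $0$ off $\Supp C$, and $\infty$ where $\Supp C \to S$ is not quasi-finite. If $C$ is a variety and the local degree is finite, it is the rank of $\widehat \OO_{C,y}$ over $\widehat \OO_{S, g(y)}$.

\begin{lemma}\label{usc}
The function $y \mapsto \deg_y(C/S)$ is upper semi-continuous.
\end{lemma}
\begin{proof}
We may assume that $C$ is a variety, quasi-finite over $S$ at $y \in C$. \'Etale maps are open and preserve local degrees. After passing to an \'etale neighborhood of $g(y)$ and to an open subset of the base change of $C$, we may assume that $C \to S$ is finite and $y$ is the only point of its fiber (\cite[18.12.1]{EGA}). The sum of the local degrees along any fiber is then the generic rank of $g_*\OO_C$. This rank is $\deg_y(C/S)$, so it bounds all the other local degrees.
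\end{proof}

\subsection{Toroidal pairs}
A {\it toroidal pair} $(Y, B)$ consists of a normal variety and a reduced divisor that at every point are formally isomorphic to a toric variety with its toric boundary, at some point. Equivalently, the \'etale log structure defined by $B$ is log regular. We call an ideal sheaf {\it monomial} if it is locally generated by functions invertible off $B$. An action of a finite group is {\it tame} if the stabilizer of every point has order prime to $p$.

\begin{theorem}\label{toroidal}
Let $(Y,B)$ be a toroidal pair. In each statement, the boundary of a variety over $Y$ is the reduced preimage of $B$.
\begin{enumerate}
\item[(a)] The normalized blow-up of a nonzero monomial ideal is toroidal.
\item[(b)] There is a projective birational morphism $Y' \to Y$ with $Y'$ smooth and with simple normal crossing boundary.
\item[(c)] Suppose that $Y$ is smooth and $B$ has simple normal crossings. Let $F'/k(Y)$ be a finite Galois extension such that the normalization of $Y$ in $F'$ is \'etale over $Y \setminus B$ and the Galois group acts tamely on it. Then the normalization of $Y$ in any intermediate field is toroidal.
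\item[(d)] Suppose that $Y$ is projective and a finite group $G$ acts tamely on $(Y,B)$ and freely on $Y \setminus B$. Then there is an equivariant projective birational morphism from a toroidal pair $(Y', B')$ to $(Y,B)$ such that $(Y'/G, B'/G)$ is toroidal.
\end{enumerate}
\end{theorem}

For (a) and (b) see \cite{Kato, Niziol} or \cite[Expos\'e~VIII]{ILO}. Part (c) is Abhyankar's lemma (\cite[Expos\'e~XIII, 5.3]{SGA1}): formally, the cover is a quotient of a Kummer cover. Part (d) is Gabber's modification theorem (\cite[Expos\'e~VIII, Theorem~1.1]{ILO}), combined with log regularity of the quotient by a very tame action (\cite[Expos\'e~VI, Theorem~3.2]{ILO}). Note that the order of $G$ is allowed to be divisible by $p$.

\section{Albanese's method for pairs}\label{albanese}

Fix a function field $F$ of transcendence degree $d \geq 2$ and elements $f_1, \ldots, f_r \in F^\times$. Choose a model $X$, a very ample divisor $H$ on it, and a dense open subset $U \subseteq X$ on which the $f_i$ are invertible.

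For any model $Y$, let $B_Y$ be the sum of the prime divisors of $Y$ whose valuations are not the valuations of prime divisors of $U$. This is a finite sum, and the $f_i$ are invertible on $Y \setminus B_Y$. If $g \colon Y' \to Y$ is a birational morphism of models, then $g_*B_{Y'} = B_Y$.

\subsection{A global degree}
We call a subspace $V \subseteq H^0(X, nH)$ {\it birational} if the ratios of its elements generate $F$. In this case we let $X_V \subseteq \PP(V)$ be the closure of the image of $X$ and let $Y_V$ be its normalization. If $L$ is the pullback of $\OO(1)$ to $Y = Y_V$, we define
\[
\Lambda(V) = \big(K_Y + B_Y + (d+1)L\big) \cdot L^{d-1}.
\]

For sections $s = (s_0, \ldots, s_d)$ of a line bundle $\mathcal L$ on $Y$, we have the {\it Jacobian}
\[
J(s) = \sum_{i = 0}^d (-1)^i s_i\, ds_0 \wedge \cdots \wedge \widehat{ds_i} \wedge \cdots \wedge ds_d
= s_0^{d+1}\, d(s_1/s_0) \wedge \cdots \wedge d(s_d/s_0).
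\]
The first expression is computed in a local trivialization. It defines a section of $\omega_Y \otimes \mathcal L^{d+1}$ on the smooth locus $Y_\sm$.

\begin{lemma}\label{nonnegative}
If $V$ is birational, then $\Lambda(V) \geq 0$.
\end{lemma}
\begin{proof}
The differentials of ratios of elements of $V$ span the $d$-dimensional space $\Omega_{F/k}$, so $J(s) \neq 0$ for some $s \in V^{d+1}$. Hence $K_Y + (d+1)L$ is linearly equivalent to an effective Weil divisor. The claim follows because $L$ is ample.
\end{proof}

\begin{lemma}\label{birational}
If $V \subseteq H^0(X, nH)$ and $2\dim V > h^0(X, (n+1)H)$, then $V$ is birational.
\end{lemma}
\begin{proof}
Otherwise there are nonzero $h_0, h_1 \in H^0(X,H)$ such that $h_1/h_0$ is not in the field generated by the ratios of elements of $V$. Then $h_0V \cap h_1V = 0$ in $H^0(X, (n+1)H)$, which contradicts the assumption.
\end{proof}

\subsection{A local invariant}\label{local}
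Let $V$ be birational, $Y = Y_V$, and $B = B_Y$. For a point $a \in X_V$, let $V_a \subset V$ be the hyperplane of sections vanishing at $a$, and put $I = \mf m_a\OO_Y$. The symbols $e = \eh(I)$, $\eb(I)$, and $\eh(I;C)$ will denote sums over the finitely many points of $Y$ above $a$.

Let $\wt Y \to Y$ be the normalized blow-up of $I$, and write $I\OO_{\wt Y} = \OO_{\wt Y}(-E)$ with $E = \sum b_jE_j$. We denote strict transforms by a tilde. The space $V_a$ generates $\OO_{\wt Y}(L - E)$, and $-E$ is ample on each $E_j$. By (\ref{geometric}),
\begin{equation}\label{degrees}
e = E \cdot (-E)^{d-1} = \sum b_j\delta_j, \quad \text{where } \delta_j = E_j \cdot (-E)^{d-1} > 0,
\end{equation}
and for any Weil divisor $C$ on $Y$ that is effective near the points above $a$,
\begin{equation}\label{divisor mult}
\eh(I; C) = -\wt C \cdot (-E)^{d-1}.
\end{equation}
Since $L$ is trivial near $E$, we have $(L-E)^d = L^d - e$ and, for any Weil divisor $D$ on $\wt Y$,
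\begin{equation}\label{mixed}
D \cdot (L-E)^{d-1} = D \cdot L^{d-1} + D \cdot (-E)^{d-1}.
\end{equation}

\begin{definition}\label{mu}
With this notation, put
\[
\mu(a) = (d+1)e - \big(K_{\wt Y} + \wt B + E_\red\big) \cdot (-E)^{d-1}.
\]
\end{definition}

For example, at a smooth point of $X_V$ we have $\mu(a) = 1 + \operatorname{mult}_a B$.

\begin{lemma}\label{mu bound}
We have $\mu(a) \geq e + 2\eb(I) + \eh(I;B)$. In particular, $\mu(a) \geq e$.
\end{lemma}
\begin{proof}
For $t \gg 0$, the direct image of $\OO_{\wt Y}(-tE)$ is $\overline{I^t}$ and its higher direct images vanish. Thus
\[
\ell(\OO_Y/\overline{I^t}) = \chi(Y, tL) - \chi(\wt Y, t(L-E)).
\]
By Riemann--Roch (\cite[Section~18.3]{Fulton}), for a Cartier divisor $A$ on a normal projective variety the coefficient of $t^{d-1}/(d-1)!$ in $\chi(tA)$ is $-\frac12 K \cdot A^{d-1}$. Comparing these coefficients and using (\ref{mixed}), we get
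\[
K_{\wt Y} \cdot (-E)^{d-1} = (d-1)e - 2\eb(I).
\]
Therefore $\mu(a) = 2e + 2\eb(I) + \eh(I;B) - \sum \delta_j$. Now use (\ref{degrees}) and Theorem~\ref{positivity}.
\end{proof}

\begin{lemma}\label{drop}
If $V$ and $V_a$ are birational, then $\Lambda(V_a) \leq \Lambda(V) - \mu(a)$.
\end{lemma}
\begin{proof}
The system $V_a$ defines a birational morphism $\wt Y \to Y_{V_a}$ under which $\OO(1)$ pulls back to $L - E$. By the projection formula,
\[
\Lambda(V_a) = \big(K_{\wt Y} + B_{\wt Y}\big) \cdot (L-E)^{d-1} + (d+1)(L^d - e).
\]
The divisor $L-E$ is nef and $B_{\wt Y} \leq \wt B + E_\red$. So, by (\ref{mixed}),
\[
\Lambda(V_a) \leq (K_Y + B) \cdot L^{d-1} + \big(K_{\wt Y} + \wt B + E_\red\big) \cdot (-E)^{d-1} + (d+1)(L^d - e),
\]
and the right-hand side is $\Lambda(V) - \mu(a)$.
\end{proof}

\subsection{The bounded model}

\begin{theorem}\label{bounded}
For $n \gg 0$ there is a birational subspace $V \subseteq H^0(X,nH)$ such that $\mu(a) \leq M_d$ for every $a \in X_V$.
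\end{theorem}
\begin{proof}
Start with $V_0 = H^0(X,nH)$. Up to terms of order $n^{d-1}$, we have
\[
\Lambda(V_0) \sim (d+1)H^d n^d, \qquad \dim V_0 \sim h^0(X, (n+1)H) \sim \frac{H^d n^d}{d!}.
\]
Since $(d+1)/(M_d + 1) < 1/(2\, d!)$, we can choose $n$ so large that
\begin{equation}\label{room}
\dim V_0 - \frac{\Lambda(V_0)}{M_d + 1} - 1 > \frac12 h^0(X, (n+1)H).
\end{equation}

Suppose that we have constructed a birational subspace $V_i \subseteq V_0$ of codimension $i$ with $\Lambda(V_i) \leq \Lambda(V_0) - i(M_d+1)$. Lemma~\ref{nonnegative} gives $i \leq \Lambda(V_0)/(M_d+1)$. If some $a \in X_{V_i}$ has $\mu(a) \geq M_d + 1$, put $V_{i+1} = (V_i)_a$. This subspace is birational by (\ref{room}) and Lemma~\ref{birational}, and it satisfies the required inequality by Lemma~\ref{drop}. As $i$ is bounded, the process stops.
\end{proof}

Theorem~\ref{intro bounded} follows from this and Lemma~\ref{mu bound}, because the contribution of each point above $a$ is nonnegative.

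\section{A uniform bound for general projections}\label{general}

In this section we assume that $p > N_d$. We fix $V$ as in Theorem~\ref{bounded} and write $Y = Y_V$ and $B = B_Y$. Let $o = (0: \cdots :0:1) \in \PP^d$. We regard $\PP^d \setminus \{o\}$ as a variety over $\PP^{d-1}$ by projection from $o$.

\begin{theorem}\label{projection}
There is a finite separable morphism $\pi \colon Y \to \PP^d$ with the following properties, where $R$ denotes the sum of $B$ and the ramification divisor of $\pi$:
\begin{enumerate}
\item[(a)] $\deg_y(Y/\PP^d) \leq N_d$ for all $y \in Y$,
\item[(b)] $o \notin \pi(\Supp R)$, and $\deg_y(R/\PP^{d-1}) \leq N_d$ for all $y \in \Supp R$.
\end{enumerate}
\end{theorem}

A general projection is not general at every point, so we must show that the projections that are bad at a given point have codimension greater than $d$. We do this by exhibiting a $(d+1)$-dimensional vector space whose nonzero members are all good. It is built from the forms
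\[
\Phi_{i,m}(u) = u_i^m - u_d^m \quad (1 \leq i < d), \qquad \Phi_{d,m}(u) = u_d^m.
\]

\begin{proposition}\label{test}
Let $a \in X_V$ and $\sigma_0 \in V \setminus V_a$. There exist $\sigma_1, \ldots, \sigma_d \in V_a$ such that the functions $u_i = \sigma_i/\sigma_0$ have the following property. Suppose that $1 \leq m \leq d+1$, $c \in k^\times$, and $x_1, \ldots, x_d \in \OO_{X_V,a}$ satisfy
\[
x_i \equiv c\,\Phi_{i,m}(u) \pmod{\mf m_a^{m+1}}.
\]
Then $dx = dx_1 \wedge \cdots \wedge dx_d$ is nonzero. Moreover, if $C = \dv_Y(dx) + B$, then at every point $y \in Y$ above $a$ the multiplicities
\[
\eh\big((x_1, \ldots, x_d)\OO_{Y,y}\big) \quad \text{and} \quad \eh\big((x_1, \ldots, x_{d-1})\OO_{Y,y}; C\big)
\]
are defined and are at most $N_d$.
\end{proposition}
\begin{proof}
We use the notation of Section~\ref{local}. Choose $\sigma_1, \ldots, \sigma_d \in V_a$ that have no common zero on $E$ as sections of $L - E$. They define a finite morphism $\psi \colon E_\red \to \PP^{d-1}$ of degree $\delta_j$ on $E_j$. By Lemma~\ref{mu bound} we have $e \leq M_d < p$, so (\ref{degrees}) shows that all $b_j$ and $\delta_j$ are less than $p$. In particular, $\psi$ is generically \'etale.

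Since $\wt Y$ is normal, there is a dense open subset $\Omega \subseteq \PP^{d-1}$ such that at every point $z \in \psi^{-1}(\Omega)$ the variety $\wt Y$ is smooth, $\psi$ is \'etale, and $z \notin \wt B$. After a general linear change of $\sigma_1, \ldots, \sigma_d$, we may assume that $\Omega$ contains the finite sets
\[
\Gamma_m = \{(\zeta_1 : \cdots : \zeta_{d-1} : 1) \mid \zeta_i^m = 1\} = \{\Phi_{1,m} = \cdots = \Phi_{d-1,m} = 0\}, \quad 1 \leq m \leq d+1.
\]
We then remove the coordinate hyperplanes from $\Omega$, so that it still contains the $\Gamma_m$.

Let $z \in \psi^{-1}(\Omega)$ lie on $E_j$, let $\tau$ be a local equation of $E_j$, and put $t_i = u_i/u_d$. The functions $t_1, \ldots, t_{d-1}, \tau$ are \'etale coordinates at $z$, and the $t_i$ are units. The congruences show that $x_d$ is a unit multiple of $\tau^{b_jm}$, and that
\[
w_i := x_i/x_d \equiv t_i^m - 1 \pmod \tau \quad \text{for } i < d.
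\]
As $m < p$, the functions $w_1, \ldots, w_{d-1}, \tau$ are also \'etale coordinates. Because $p$ does not divide $b_jm$,
\[
dx = x_d^{d-1}\, dw_1 \wedge \cdots \wedge dw_{d-1} \wedge dx_d
= (\text{unit}) \cdot \tau^{b_jmd - 1}\, dw_1 \wedge \cdots \wedge dw_{d-1} \wedge d\tau.
\]
Every $E_j$ meets $\psi^{-1}(\Omega)$. We conclude that $dx \neq 0$, that $\wt C$ does not meet $\psi^{-1}(\Omega)$, and that
\[
\dv_{\wt Y}(dx) + \wt B + E_\red = \wt C + mdE.
\]
The divisor $C$ is effective near the points above $a$. Intersecting with $(-E)^{d-1}$ and using (\ref{degrees}), (\ref{divisor mult}), and Definition~\ref{mu}, we obtain
\[
\eh(I;C) = \mu(a) + (md - d - 1)e \leq M_d + (d^2 - 1)M_d = d^2M_d.
\]

The forms $\Phi_{1,m}, \ldots, \Phi_{d,m}$ have no common zero, so $x_1, \ldots, x_d$ generate $\OO_{\wt Y}(-mE)$ near $E$. Thus they form a system of parameters at each point above $a$, and by (\ref{geometric}) the sum of their multiplicities at these points is
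\[
m^de \leq (d+1)^dM_d \leq N_d.
\]
Similarly, $\wt C$ avoids $\psi^{-1}(\Gamma_m)$, so $x_1, \ldots, x_{d-1}$ generate $\OO_{\wt Y}(-mE)$ near $\wt C \cap E$. Applying (\ref{geometric}) to each component of $C$, we see that the sum of their multiplicities on $C$ is
\[
m^{d-1}\eh(I;C) \leq (d+1)^{d-1}d^2M_d = N_d. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{projection}]
Let $W = \Sym^{d+1}V$ and $\mathcal W = W^{d+1}$. An element $s = (s_0, \ldots, s_d)$ of $\mathcal W$ defines a map $\pi_s$ to $\PP^d$ outside its base locus in $Y$. Let $\mathcal W^\circ \subseteq \mathcal W$ be the open set where the section $J(s)$ is not identically zero, and for $s \in \mathcal W^\circ$ put $R_s = \dv J(s) + B$. Consider the open set
\[
\mathcal U = \{(y,s) \in Y \times \mathcal W \mid s_0, \ldots, s_{d-1} \text{ do not all vanish at } y\}.
\]
Call $(y,s) \in \mathcal U$ {\it good} if $s \in \mathcal W^\circ$ and both local degrees $\deg_y(Y/\PP^d)$ and $\deg_y(R_s/\PP^{d-1})$, taken with respect to $\pi_s$, are at most $N_d$. Let $\mathcal B \subseteq \mathcal U$ be the set of the remaining pairs.

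\smallskip
{\it Step 1: $\mathcal B$ is closed in $\mathcal U$.}
Let $\mathcal R$ be the Weil divisor on $Y \times \mathcal W^\circ$ given by the sum of $B \times \mathcal W^\circ$ and the divisor of the universal Jacobian. By Lemma~\ref{usc}, the local degree of $\mathcal R$ over $\PP^{d-1} \times \mathcal W^\circ$ is upper semi-continuous on $\mathcal U \cap (Y \times \mathcal W^\circ)$. We claim that its value at $(y,s)$ is $\deg_y(R_s/\PP^{d-1})$.

The fiber of $\Supp \mathcal R$ over $s$ is a proper subset of $Y$, so it has pure dimension $d-1$ by Krull's theorem. Its generic points therefore lie in $Y_\sm$. On $Y_\sm \times \mathcal W^\circ$ the divisor $\mathcal R$ is Cartier, hence Cohen--Macaulay, and it restricts to $R_s$. So the fiber is $\Supp R_s$, and the multiplicity of the ideal $\mf m_s$ on $\mathcal R$ at the generic point of a component of the fiber is the coefficient of that component in $R_s$. The claim is now Lech's associativity formula for a system of parameters (\cite{Lech}), applied to coordinates on $\mathcal W$ followed by coordinates on $\PP^{d-1}$. The same formula identifies $\deg_y(Y/\PP^d)$ with the local degree of $\mathcal U$ over $\PP^d \times \mathcal W$. Thus goodness is an open condition.

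\smallskip
{\it Step 2: every fiber $\mathcal B_y$ has codimension at least $d+1$ in $\mathcal W$.}
Let $a \in X_V$ be the image of $y$, choose $\sigma_0, \ldots, \sigma_d$ as in Proposition~\ref{test}, and use $\sigma_0^{d+1}$ to evaluate elements of $W$ at $y$. The subgroup of $\mathrm{GL}_{d+1}$ fixing $o$ acts on $\mathcal W$ and preserves $\mathcal B_y$. It is transitive on the possible values $s(y)$ for $(y,s) \in \mathcal U$. So it suffices to bound the codimension of $\mathcal B_y$ among the tuples with $s(y) = (1, 0, \ldots, 0)$.

Fix $s_0$ with $s_0(y) = 1$, and let $W_a \subset W$ consist of the forms vanishing at $a$. The set
\[
\mathcal C = \{(s_1, \ldots, s_d) \in W_a^d \mid (s_0, s_1, \ldots, s_d) \in \mathcal B_y\}
\]
is closed by Step 1, and it is stable under scaling. Consider the linear map $k^{d+1} \to W_a^d$ that sends $(c_1, \ldots, c_{d+1})$ to
\[
s_i = \sum_{m=1}^{d+1} c_m\, \sigma_0^{d+1-m}\, \Phi_{i,m}(\sigma_1, \ldots, \sigma_d), \quad 1 \leq i \leq d.
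\]
For a nonzero vector, let $m$ be the least index with $c_m \neq 0$. Then $x_i = s_i/s_0$ is congruent to $c_m\Phi_{i,m}(u)$ modulo $\mf m_a^{m+1}$, and $R_s = \dv_Y(dx) + B$ near $y$. By Proposition~\ref{test}, $(y,s)$ is good. Hence the map is injective, and its image meets the cone $\mathcal C$ only at the origin. Every component of $\mathcal C$ contains the origin, so $\mathcal C$ has codimension at least $d+1$ in $W_a^d$. This holds for every $s_0$, which proves the assertion.

\smallskip
{\it Step 3.} By Steps 1 and 2, $\dim \mathcal B < \dim \mathcal W$. So, for a general $s$, all pairs $(y,s) \in \mathcal U$ are good. By Bertini's theorem for very ample systems, we may also assume that the hypersurfaces $s_0, \ldots, s_{d-1}$ meet $X_V$ transversally in finitely many smooth points, none of which lies on $\{s_d = 0\}$ or on the image of $B$. Then $\pi = \pi_s$ is a morphism. It is finite because $L$ is ample, and separable because $J(s) \neq 0$. It is \'etale at the points of $\pi^{-1}(o)$, and these points are not on $R_s$. All other points are good, so (a) and (b) hold.
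\end{proof}

\section{Resolution of singularities}\label{resolution}

\subsection{Tame covers}
The total degrees of the covers in Theorem~\ref{projection} are not bounded, but tameness depends only on the local degrees.

\begin{lemma}\label{tame}
Let $S$ be a smooth variety and let $R_1, \ldots, R_n$ be varieties that are finite and surjective over $S$, with all local degrees less than $p$. Then the extensions $k(R_j)/k(S)$ are separable. Let $F'$ be the compositum of their Galois closures, with Galois group $G$. If $T \to S$ is a birational morphism from a normal variety, then $G$ acts tamely on the normalization of $T$ in $F'$.
\end{lemma}
\begin{proof}
Let $s \in S$ and let $\mathcal F$ be the fraction field of $\widehat \OO_{S,s}$. Then
\[
k(R_j) \otimes_{k(S)} \mathcal F = \prod_{y \mapsto s} \widehat \OO_{R_j,y} \otimes_{\widehat \OO_{S,s}} \mathcal F.
\]
Each factor is reduced, by excellence, and has dimension less than $p$ over $\mathcal F$. So this algebra is a product of separable field extensions of degree less than $p$. In particular, $k(R_j)/k(S)$ is separable.

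Let $S'$ be the normalization of $S$ in $F'$. The stabilizer of a point of $S'$ above $s$ is the Galois group of $F'\mathcal F/\mathcal F$. It embeds in a product of symmetric groups of degree less than $p$, so its order is prime to $p$. Finally, the normalization of $T$ in $F'$ maps equivariantly to $S'$, so its stabilizers are subgroups of those of $S'$.
\end{proof}

Next, we separate the sections of a $\PP^1$-bundle. The lemma is an explicit substitute for the stable pointed curves used in \cite{deJong, AdJ}.

\begin{lemma}\label{sections}
Let $(T, \Sigma)$ be a toroidal pair and let $P \to T$ be a Zariski locally trivial $\PP^1$-bundle with a section $D_\infty$. Let $D_1, \ldots, D_n$ be sections that are disjoint from $D_\infty$ and pairwise disjoint over $T \setminus \Sigma$. Let $Q$ be the normalized blow-up of
\[
\mf a = \prod_{i<j} \big(\OO_P(-D_i) + \OO_P(-D_j)\big).
\]
Then $Q$ is toroidal, with boundary the union of the preimages of $\Sigma, D_1, \ldots, D_n$.
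\end{lemma}
\begin{proof}
Away from $D_1, \ldots, D_n$ nothing is blown up and $P$ is smooth over $T$. So we may shrink $T$ and replace $P$ by $P \setminus D_\infty = T \times \mathbb A^1$. Then $D_i$ has an equation $z_i = z - a_i$, where $a_i$ is a function on $T$, and the differences $a_i - a_j$ are invertible off $\Sigma$.

Fix $i$ and give $P$ the toroidal boundary consisting of $D_i$ and the preimage of $\Sigma$. The ideals $(z_i, z_j) = (z_i, a_i - a_j)$ are monomial. By Theorem~\ref{toroidal}(a), the normalized blow-up $Q_i$ of $\prod_{j \neq i}(z_i,z_j)$ is toroidal. Let $O_i \subseteq Q_i$ be the open set where $z_j$ generates $(z_i,z_j)$ for all $j \neq i$. On $O_i$ each $z_j$ divides $z_i$, so it is invertible off the boundary. Thus the boundary of $O_i$ contains the preimages of all the $D_j$, and $\mf a$ is monomial on $O_i$. By Theorem~\ref{toroidal}(a) again, the preimage of $O_i$ in $Q$ is toroidal with the stated boundary.

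In a local ring of $Q$ all the ideals $(z_i,z_j)$ are principal, so $z_1, \ldots, z_n$ are totally ordered by divisibility. Hence some $z_i$ is divisible by all the others, and the point lies above $O_i$. So the preimages of the $O_i$ cover $Q$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $d$, noting that $N_{d-1} \leq N_d$. For $d \leq 1$ it is enough to normalize, so let $d \geq 2$ and $F = k(X)$. Embed $X$ in a projective space with coordinates $h_0, \ldots, h_r$, and let $g_1, \ldots, g_l$ be forms of a common degree $m$ that cut out $Z$ in $X$. We may assume that none of the $h_i$ and $g_j$ vanishes identically on $X$. Apply Theorem~\ref{bounded} to the functions
\begin{equation}\label{functions}
h_i/h_0 \quad \text{and} \quad g_j/h_0^m.
\end{equation}
We obtain a model $Y$ and a divisor $B$ off which these functions are invertible.

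Let $\pi \colon Y \to \PP^d$ and $R$ be as in Theorem~\ref{projection}, and let $D = \pi(\Supp R)$ with its reduced structure. By purity of the branch locus (\cite[Expos\'e~X, 3.1]{SGA1}), $\pi$ is \'etale over $\PP^d \setminus D$.

\smallskip
{\it Step 1: the base.}
The blow-up $P$ of $\PP^d$ at $o$ is a $\PP^1$-bundle over $S = \PP^{d-1}$. Since $o \notin D$, we can regard $D$ as a divisor in $P$ disjoint from the exceptional section. It is finite and flat over $S$.

The components $R_j$ of $\Supp R$ are finite and surjective over $S$, with local degrees at most $N_d < p$. Let $F'/k(S)$ and $G$ be given by Lemma~\ref{tame}. The function field of each component of $D$ is contained in some $k(R_j)$, so the generic fiber of $D \to S$ is \'etale and splits over $F'$. Choose a closed subset $\Sigma \subsetneq S$ off which both $D$ and the normalization of $S$ in $F'$ are \'etale over $S$.

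By the induction hypothesis, there is a birational morphism $T \to S$ from a smooth projective variety such that the preimage of $\Sigma$ is a simple normal crossing divisor. Let $T'$ be the normalization of $T$ in $F'$ and let $\Sigma' \subset T'$ be the preimage of $\Sigma$. The group $G$ acts freely on $T' \setminus \Sigma'$, and it acts tamely on $T'$ by Lemma~\ref{tame}. By Theorem~\ref{toroidal}(c), $(T', \Sigma')$ is toroidal.

\smallskip
{\it Step 2: the branch locus.}
The scheme $D \times_S T'$ is finite and flat over $T'$ with split generic fiber. Each of its irreducible components is therefore finite and birational over the normal variety $T'$, so it is a section of $P \times_S T'$. These sections are permuted by $G$ and are pairwise disjoint over $T' \setminus \Sigma'$.

Lemma~\ref{sections} gives a projective toroidal variety $Q'$ with an equivariant birational morphism to $P \times_S T'$, whose boundary is the union of the preimages of $\Sigma'$ and $D$. Since $Q'$ maps equivariantly to $T'$, the action of $G$ on $Q'$ is tame, and it is free off the boundary. Apply Theorem~\ref{toroidal}(d), pass to the quotient, and resolve it by Theorem~\ref{toroidal}(b). The result has function field $k(Q')^G = k(\PP^d)$, and the invariant morphism to $\PP^d$ descends to it. We thus obtain a smooth projective variety $Q$, a birational morphism $Q \to \PP^d$, and a simple normal crossing divisor $\Delta \subset Q$ containing the preimage of $D$.

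\smallskip
{\it Step 3: the cover.}
Let $Y_1$ be the normalization of $Q$ in $F$. The normalization of $Q$ in the Galois closure of $F/k(\PP^d)$ is \'etale over $Q \setminus \Delta$. By Theorem~\ref{projection}(a) and Lemma~\ref{tame}, applied now to $Y \to \PP^d$, the Galois group acts tamely on it. So Theorem~\ref{toroidal}(c) shows that $Y_1$ is toroidal, with boundary the preimage of $\Delta$.

Since $Y$ is the normalization of $\PP^d$ in $F$, there is a morphism $Y_1 \to Y$, and the preimage of $B$ lies in the boundary. By Theorem~\ref{toroidal}(b), we obtain a smooth model $Y_2$ of $F$ and a simple normal crossing divisor $B_2$ off which the functions (\ref{functions}) are invertible.

\smallskip
{\it Step 4: the morphism to $X$.}
For $n \gg 0$, the sheaf $\sum_i (h_i/h_0)\OO_{Y_2}(-nB_2)$ is a monomial ideal. Its normalized blow-up $Y_3$ is toroidal, and the birational map from $Y_3$ to $X$ is a morphism. Over the open set $h_i \neq 0$ of $X$, the preimage of $Z$ is defined by the regular functions $g_j/h_i^m$, which are invertible off the boundary. These functions generate a monomial ideal on $Y_3$. Take its normalized blow-up and resolve it by Theorem~\ref{toroidal}(b). On the resulting smooth projective variety $X'$, the preimage of $Z$ is a divisor contained in the simple normal crossing boundary. This completes the induction.
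\end{proof}

\section{Applications}

We continue to assume that $k$ is algebraically closed of characteristic $p > N_d$. First, the variety does not need to be projective.

\begin{cor}
Let $X$ be a variety of dimension at most $d$ over $k$ and let $Z \subsetneq X$ be closed. Then there is a projective birational morphism $X' \to X$ such that $X'$ is smooth and the preimage of $Z$ is the support of a simple normal crossing divisor.
\end{cor}
\begin{proof}
By Chow's lemma we may assume that $X$ is quasi-projective. Apply Theorem~\ref{main} to a projective closure of $X$ and the closure of $Z$, and restrict the result to $X$.
\end{proof}

Second, we obtain local uniformization without extending the function field and without any condition on the rank, the residue field, or the defect of the valuation.

\begin{cor}\label{LU}
Let $F/k$ be a function field of transcendence degree at most $d$, let $\OO \supseteq k$ be a valuation ring of $F$, and let $f_1, \ldots, f_r \in \OO$ be nonzero. Then $\OO$ dominates a regular local ring $A$, essentially of finite type over $k$ and with fraction field $F$, in which each $f_i$ is a unit times a monomial in one fixed regular system of parameters.
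\end{cor}
\begin{proof}
Enlarge the list so that it generates $F$. Let $X$ be a projective closure of $X_0 = \operatorname{Spec} k[f_1, \ldots, f_r]$ and let $Z$ be the closure of the zero set of $f_1 \cdots f_r$. Take $X'$ as in Theorem~\ref{main} and let $A$ be the local ring at the center of $\OO$ on $X'$. The center lies over $X_0$, so the $f_i$ belong to $A$. Their zero sets are contained in a simple normal crossing divisor, and the claim follows by unique factorization.
\end{proof}

\section{Open problems}

The construction in Section~\ref{resolution} modifies smooth points as well as singular ones.

\begin{question}
For $p$ large in terms of $d$, can the morphism in Theorem~\ref{main} be chosen to be an isomorphism over the smooth locus of $X \setminus Z$?
\end{question}

The projections in Theorem~\ref{bounded} are made from one rational point at a time, so they need not respect a Galois action.

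\begin{question}
Does Theorem~\ref{main} hold over every perfect field of characteristic $p > N_d$? Is there an analogue for arithmetic schemes with large residue characteristics?
\end{question}

Theorem~\ref{intro bounded} holds for all $p$, but for small $p$ the singularities that it leaves can still be wild. Frobenius invariants may be more useful on this restricted class than they are in general, which suggests the following form of the questions in \cite{Smirnov}.

\begin{question}
Can the global degree $\Lambda$ be modified so that the resulting model is F-pure in every characteristic? How close to $1$ can its Hilbert--Kunz multiplicities be made?
\end{question}

\end{document}
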